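% Claude. Autonomous unpublished manuscript
\input amstex
\documentstyle{amsppt}
\magnification=\magstep1
\TagsOnRight
\topmatter
\title Field identifications in coset conformal field theories \endtitle
\abstract
The sectors of a coset $H\subset G$ are expected to be governed by the common center of $G$ and $H$. The exceptions are known as Maverick cosets. We classify them when no level is equal to one: they occur only at level two, in two infinite series and twelve further cases. For all other such cosets we determine which branching functions are nonzero, and we find the sectors and their fusion rules. The main tool is a double commutant theorem for loop groups. It also shows that the recently constructed Haagerup conformal field theory is not a coset, for any groups and any levels, and cannot be reached from cosets by tensor products, orbifolds and simple current extensions. Thus cosets and orbifolds do not exhaust the unitary rational theories.
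\endabstract
\endtopmatter
\document

\heading \S1. Introduction \endheading

Most known unitary rational conformal field theories are built from the cosets $H\subset G$ of Wess-Zumino-Witten (WZW) models. Moore and Seiberg [MS] proposed that cosets, together with orbifolds, account for all of them. They also proposed a description of the sectors of a coset, as those of a Chern-Simons theory for $G\times H$ divided by the common center. This paper is concerned with both proposals.

The second one is the problem of {\it field identification} (cf. [Ge], [SY], [FSS]). Restricting a positive energy representation $\Lambda$ of the loop group $LG$ to $LH$ gives representations $(\Lambda,\lambda)$ of the coset, and one has to decide which of them contain the vacuum. The common center of $G$ and $H$ always supplies such pairs. Kac and Wakimoto [KW] showed that there are no others for diagonal inclusions and for Cartan subgroups. Xu [X1] set up the theory of cosets in terms of subfactors, and used these results to compute the fusion rules of such cosets in type $A$. In general there can be other pairs, as Dunbar and Joshi discovered ([DJ1], [DJ2], see also [PSW]). They called these cosets {\it Maverick}. Fr\"ohlich, Fuchs, Runkel and Schweigert [FFRS] showed that the identifications of a rational coset form a commutative algebra which determines its sectors, but this does not say what the algebra is. As far as we know, no general condition excluding Maverick behaviour has been proved.

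We compute this algebra. Suppose that $H$ contains no simple factor of $G$, and that no simple factor of $H$ lies inside a single simple factor of $G$ of level one. We prove (Th. 4.1 and Th. 4.3) that the coset is Maverick if and only if it has, as a direct factor, one of the following inclusions {\it at level two}:
\roster
\item"(a)" $so(n)\subset su(n)$, $n\geq 3$;
\item"(b)" $so(n_1)\oplus\dots\oplus so(n_s)\subset so(n_1+\dots+n_s)$, $s\geq 2$, $\gcd(n_1,\dots,n_s)\geq 3$;
\item"(c)" $C_4\subset E_6$;
\item"(d)" $A_7$, $so(8)\subset A_7$, $D_6A_1$, $D_4A_1^3$ or $A_1^7$ in $E_7$;
\item"(e)" $D_8$, $E_7A_1$, $D_6A_1^2$, $D_4^2$, $D_4A_1^4$ or $A_1^8$ in $E_8$.
\endroster
Series (a) and several other entries were found in [DJ1], [DJ2]. In particular the description of [MS] is correct for every subgroup $H$ as soon as all levels are at least three. Th. 4.2 then extends the fusion rules of Th. 4.3 of [X1] to all these cosets.

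The first proposal, on the other hand, is false. The double of the Haagerup subfactor has long been a candidate counterexample (cf. [HRW], [EG]), and it has recently been realized by a completely rational conformal net of central charge $8$ ([Hu], [DJX]). The obstacle to proving that this net is not a coset is that the double commutant of $LH$ might be an unknown extension of a WZW model, and such extensions have not been classified. We remove this obstacle and prove (Th. 5.2, Cor. 5.3) that the Haagerup net is not related to any coset by orbifolds and simple current extensions. Here there is no restriction on the groups or on the levels.

The paper is organized as follows. In section 2 we fix notations and describe the identifications of a coset in categorical terms. Prop. 2.1 supplies the finiteness of index needed for this, and Prop. 2.2 is an application of [DNO] in the spirit of [FFRS] and [X3].

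Section 3 contains the double commutant theorem, Th. 3.1. The idea is that the adjoint representation of each simple factor of $H$ has small conformal weight, and so remains irreducible when it is induced to the double commutant. Since it also occurs in a representation of $LG$, the induced representation is local, and this forces the double commutant to consist of simple currents. Irreducibility of small induced representations goes back to Ocneanu, and is used in [Sch] and [Ga2] to bound levels of extensions.

In section 4 we show that further identifications require a constituent of $\frak g/\frak h$ to be fixed by a simple current. Comparing lengths of roots and coroots then forces the level to be two, and leads to the list above. Section 5 is about the Haagerup net.

Two things are not done here. At level one we reduce the problem to the decomposition of $\frak g/\frak h$ for the classical groups and $G_2$, but we do not list the Maverick cosets, and Th. 3.1 does not cover subgroups of $E_6$, $E_7$, $E_8$, $F_4$. Also, Cor. 5.3 does not exclude that the Haagerup net is an exceptional extension of a coset.

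\heading \S2. Cosets and their identifications \endheading

\subheading{2.1 Notations}
Let $G$ be a compact, simply connected, semisimple Lie group. Its Lie algebra $\frak g=\bigoplus_a\frak g_a$ has simple factors $\frak g_a$, with levels $k_a\geq1$. Let $H\subset G$ be a closed connected subgroup, with Lie algebra $\frak h=\frak z\oplus\bigoplus_i\frak h_i$, where $\frak z$ is the center and the $\frak h_i$ are simple. We use the same letters for complexifications. If $j_{ia}\geq0$ is the Dynkin index of the projection $\frak h_i\to\frak g_a$, then $\frak h_i$ has level $\ell_i=\sum_ak_aj_{ia}$. We write $\theta_i$, $\rho_i$, $h_i^\vee$ for the highest root, Weyl vector and dual Coxeter number of $\frak h_i$.

On a simple Lie algebra, $(\,,)$ is the invariant form for which long roots have square length $2$. On $\frak g$ we use $\langle\,,\rangle=\sum_ak_a(\,,)_a$, with norm $\|\cdot\|$. Choose Cartan subalgebras $\frak t_H\subset\frak t$, and identify each with its dual by $\langle\,,\rangle$. The root, coroot and coweight lattices of $G$ are $Q$, $Q^\vee$, $P^\vee$. Put $L=\frak z\cap Q^\vee$.

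Let $\Cal A_G$ be the conformal net of $LG$. Let $\Cal A_{\frak h}$ be the subnet which is the tensor product of the loop group nets of the $\frak h_i$ and the net of the lattice $L$. Both are completely rational, and their categories of representations $\Cal C_G$ and $\Cal C_{\frak h}$ are the usual modular categories of affine and lattice vertex operator algebras ([Gui]). We denote their simple objects by highest weights $\Lambda$ and $\lambda=(\lambda_z,(\lambda_i)_i)$, where $\lambda_z\in L^*/L$. The vacuum is $0$, and $\theta_i$ also denotes the weight whose only nonzero component is $\theta_i$. The conformal weight of $\lambda$ is
$$
\Delta_\lambda=\tfrac12\|\lambda_z\|^2+\sum_i\frac{(\lambda_i,\lambda_i+2\rho_i)}{2(\ell_i+h_i^\vee)} .
$$

The coset net is $\Cal A_{G/H}(I)=\Cal A_{\frak h}(I)'\cap\Cal A_G(I)$ (cf. \S2.1 of [X1]). The decompositions
$$
\Cal H^\Lambda=\bigoplus_\lambda\Cal H_{\Lambda,\lambda}\otimes\Cal H_\lambda
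$$
define representations $(\Lambda,\lambda)$ of $\Cal A_{G/H}$ on $\Cal H_{\Lambda,\lambda}$. Their conformal Hamiltonian is the {\it coset energy} $L_0^c=L_0^{\frak g}-L_0^{\frak h}\geq0$. We call $(\Lambda,\lambda)$ an {\it identification} if $L_0^c$ has a nonzero kernel on $\Cal H_{\Lambda,\lambda}$. The dimension of this kernel is the multiplicity of the vacuum in $(\Lambda,\lambda)$.

We identify $\frak g$ with the vectors of energy one in $\Cal H^0$. Those orthogonal to $\frak h$ are primary for $\frak h$. We call $\frak h$ {\it saturated} if it is the whole kernel of $L_0^c$ on $\frak g$. In general this kernel is a saturated subalgebra which contains $\frak h$ conformally and has the same coset.

By a {\it simple current} we always mean the spectral flow $J_\xi$ of the vacuum by a coweight $\xi$, with $\xi_z\in L^*$. One can choose $\xi$ so that each $\xi_i$ is zero or dominant minuscule. Then $J_\xi$ has highest weight $\xi$, and $J_\xi\otimes\mu=\xi+w_\xi\mu$ for an element $w_\xi$ of the Weyl group. The monodromy of $J_\xi$ with $\lambda$ is $e^{2\pi i\lambda(\xi)}$. The same notation is used for $G$.

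For a modular category $\Cal D$, we write $\Cal K'$ for the centralizer of a subcategory $\Cal K$, and $\overline{\Cal D}$ for the opposite category with reversed braiding. We write $\Cal D^0_A$ for the local modules over a connected \'etale algebra $A$. The free module $A\otimes X$ is local if and only if $X$ centralizes $A$ (cf. [DMNO]). Irreducible finite index local extensions of a completely rational net correspond to such algebras, and their representations to local modules (cf. [BKL]).

\subheading{2.2 Finite index}
In [X1] the following property is called cofiniteness, and is proved for several series of cosets. We need it for all cosets, so we include a proof.

\proclaim{Proposition 2.1}
The inclusion $\Cal A_{\frak h}\otimes\Cal A_{G/H}\subset\Cal A_G$ has finite index, and $\Cal A_{G/H}$ is completely rational.
\endproclaim
\demo{Proof}
Put $N=\Cal A_{\frak h}(I)$, $M=\Cal A_G(I)$, $P=N'\cap M$, and identify $\Cal H^0$ with $L^2M$. For a conformal inclusion the spaces $\Cal H_{0,\lambda}$ are finite dimensional and there is nothing to prove. So we assume that $P$ is a type $III$ factor.

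Since $\Cal A_{\frak h}$ is strongly additive, $\Cal H_{0,\lambda}=\text{Hom}_{N-N}(\Cal H_\lambda,L^2M)$ as a $P$-$P$ bimodule. Also $\Cal H_{0,0}=L^2P$ (Th. 2.3 of [X1], Prop. 7.8 of [CKLW]). By (3.1) of [X1] the index in question is the finite sum $\sum_\lambda d_\lambda d_{(0,\lambda)}$. So we must show that each nonzero $\Cal H_{0,\lambda}$ has finite index.

Let $\sigma\in\text{End}(N)$ be conjugate to $\lambda$. Let $Y$ be the $N$-$M$ bimodule $L^2M$ with left action twisted by $\sigma$. Its endomorphism algebra is $R=\sigma(N)'\cap M\supset P$. By Frobenius reciprocity
$$
\Cal H_{0,\lambda}\cong\text{Hom}_{N-N}(L^2N,Y),
$$
with $P$ acting on the left through $R$.

First, $P\subset R$ has finite index. Choose isometries $r\in\text{Hom}(id,\sigma\bar\sigma)$ and $\bar r\in\text{Hom}(id,\bar\sigma\sigma)$ in $N$ with $\sigma(\bar r)^*r=d_\sigma^{-1}$. Then $E(x)=r^*xr$ is a normal conditional expectation from $R$ onto $P$. For $x\in R$ we have $x=d_\sigma\,\sigma(\bar r)^*xr$, and hence $x^*x\leq d_\sigma^2E(x^*x)$.

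Next, let $e$ be the central projection of $R$ onto the part of $Y$ which is quasi-contained in ${}_NL^2M_M$. We claim that every $N$-$N$ isometry $T:L^2N\to Y$ has range in $eY$. Compressing the right action of $M$ by $T$ gives a normal expectation $E_1:M\to N$. The range of $T$ generates the Stinespring bimodule of $E_1$. Let $E_0$ be the vacuum preserving expectation. Then $E_2=\frac12(E_0+E_1)$ is faithful, so its Stinespring bimodule is ${}_NL^2M_M$. This contains the one of $E_1$, because $2E_2-E_1$ is completely positive. The claim follows.

The endomorphism algebra of ${}_NL^2M_M$ is the type $III$ factor $P$. Therefore $eY\cong{}_NL^2M_M$, and so $\Cal H_{0,\lambda}\cong L^2P$ with $Re$ acting as the commutant of the right action of $P$. Thus the index of $\Cal H_{0,\lambda}$ is that of $Pe\subset Re$, which is finite. Complete rationality passes to finite index subnets and to tensor factors by [L].
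\enddemo

\subheading{2.3 The algebra of identifications}
Let $\Cal C_{G/H}$ be the category of representations of the coset. Let $m_{\Lambda,\lambda}$ be the dimension of the kernel of $L_0^c$ on $\Cal H_{\Lambda,\lambda}$, and put
$$
A=\bigoplus_\lambda m_{0,\lambda}\,\lambda\in\Cal C_{\frak h},\qquad
B=\bigoplus_{\Lambda,\lambda}m_{\Lambda,\lambda}\,\Lambda\boxtimes\bar\lambda\in\Cal C_G\boxtimes\overline{\Cal C_{\frak h}} .
$$
The object $A$ describes the {\it double commutant} $\Cal A_{G/H}(I)'\cap\Cal A_G(I)$ as an extension of $\Cal A_{\frak h}$. Every $\Cal H^\Lambda$ is a representation of this extension, so it is a direct sum of objects of $\Cal D=(\Cal C_{\frak h})^0_A$.

We use the following theorem (Th. 3.6 and Prop. 3.7 of [DNO]). Let $X$ be a connected \'etale algebra in $\Cal D_1\boxtimes\Cal D_2$, and put $X_j=X\cap\Cal D_j$. Then, as an algebra over $X_1\boxtimes X_2$,
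$$
X=\bigoplus_{M\in\text{Irr}\,\Cal K_1}M\boxtimes\tau(M)^*, \tag 2.1
$$
where $\Cal K_j\subset(\Cal D_j)^0_{X_j}$ are fusion subcategories and $\tau:\Cal K_1\to\Cal K_2$ is an equivalence which reverses the braiding. If $X$ is Lagrangian, then $\Cal K_j=(\Cal D_j)^0_{X_j}$.

\proclaim{Proposition 2.2}
(1) $A$ and $B$ are connected \'etale algebras, and $\Cal C_{G/H}\simeq(\Cal C_G\boxtimes\overline{\Cal C_{\frak h}})^0_B$. Under this equivalence $(\Lambda,\lambda)$ is the largest local submodule of $B\otimes(\Lambda\boxtimes\bar\lambda)$. \par
(2) The simple objects of $\Cal D$ which occur in $\Cal H^0$ span a fusion subcategory $\Cal F$. It is generated by those which contribute to $\frak g\subset\Cal H^0$. \par
(3) There is a fully faithful braided tensor functor $\Cal F'\to\Cal C_G$, $M\mapsto\Lambda(M)$. The identifications are the pairs $(\Lambda(M),\lambda)$ with $M\in\Cal F'$ simple and $\lambda\subset M$.
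\endproclaim
\demo{Proof}
By Prop. 2.1, $\Cal A_G$ is given by an algebra $\Theta$ in $\Cal C_{\frak h}\boxtimes\Cal C_{G/H}$. It meets the first factor in $A$. It meets the second factor trivially, since $(0,0)$ is the vacuum.

Ad (1): By Cor. 3.30 of [DMNO], the object $\bigoplus\bar\Lambda\boxtimes\lambda\boxtimes(\Lambda,\lambda)$ is a Lagrangian algebra in $(\overline{\Cal C_G}\boxtimes\Cal C_{\frak h})\boxtimes\Cal C_{G/H}$. It meets the two factors in $\bar B$ and $1$. Apply (2.1) and compare multiplicities.

Ad (2): Apply (2.1) to $\Theta$, and let $\Cal F=\Cal K_1$. A fusion subcategory of $\Cal F$ defines a subnet of $\Cal A_G$. If its vacuum space contains $\frak g$, it is all of $\Cal A_G$, because $\Cal A_G$ is generated by currents.

Ad (3): Regard $\Theta$ as an algebra in $\Cal D\boxtimes\Cal C_{G/H}$. It meets $\Cal D$ trivially, so the functor $M\mapsto\Lambda(M)=\Theta\otimes(M\boxtimes1)$ is fully faithful. The module $\Lambda(M)$ is local exactly when $M\in\Cal F'$. Finally, for simple $M$, we have $M\boxtimes1\subset\Lambda$ if and only if $\Lambda\cong\Lambda(M)$.
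\enddemo

\subheading{2.4 Weights}
Let $\Cal C(\frak s,\ell)$ be the category of a simple Lie algebra $\frak s$ at level $\ell$. Let $\theta$ be the highest root, and let $\Cal R$ be the subcategory of weights in the root lattice.

\proclaim{Lemma 2.3}
(1) A vector of weight $\beta$ and energy $E$ in $\Cal H^\Lambda$ satisfies $E\geq\frac12\|\beta\|^2$. Equality occurs exactly when $\beta\in P^\vee$, $\Lambda=J_\beta$ and the vector is the extremal vector of weight $\beta$. The same holds for $\frak h$. \par
(2) A fusion subcategory of $\Cal C(\frak s,\ell)$ is pointed or contains $\Cal R$, with the following exceptions at level two: subcategories of integer dimension in types $B$ and $D$, and a Fibonacci and an Ising subcategory for $E_7$. If $\ell\geq2$, then $\theta$ generates $\Cal R$. \par
(3) The simple objects of $\Cal R'$ are the simple currents. \par
(4) If $\mu\neq0$ and $(\mu,\theta)<\ell$, then $\theta\subset\mu\otimes\mu^*$.
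\endproclaim
\demo{Proof}
(1) is Prop. 11.4(a) and Th. 13.11 of [Kac]. (2) is contained in the list of all fusion subcategories in Th. 1 of [Sa]. In (3), the simple currents centralize $\Cal R$, and their number is $\dim\Cal C(\frak s,\ell)/\dim\Cal R=\dim\Cal R'$.

Ad (4): Fusion spaces consist of the invariant trilinear forms which vanish on components of spins $p,q,r$ for the $sl_2$ of $\theta$ whenever $p+q+r>\ell$ (cf. [Be]). Here $p+q+r\leq1+(\mu,\theta)\leq\ell$. So the form given by the action of $\frak s$ on the module $\mu$ qualifies.
\enddemo

\proclaim{Lemma 2.4}
The identifications $(\Lambda,\lambda)$ in which $\lambda$ is a simple current are the pairs $(J_\xi,J_\xi)$ with $\xi\in P^\vee\cap\frak t_H$. Each has multiplicity one.
\endproclaim
\demo{Proof}
Let $v\in\Cal H^\Lambda$ be a highest weight vector of $J_\xi$ with zero coset energy. It has energy $\frac12\|\xi\|^2$. Each $\frak t$-weight $\beta$ occurring in $v$ projects orthogonally to $\xi$, so $\|\beta\|\geq\|\xi\|$. By Lemma 2.3(1), $\beta=\xi\in P^\vee$, $\Lambda=J_\xi$ and $v$ is extremal. Conversely, take the extremal vector of weight $\xi\in P^\vee\cap\frak t_H$. On it $\frac12\|\xi\|^2=L_0^{\frak g}\geq L_0^{\frak h}\geq\frac12\|\xi\|^2$, so it gives such an identification.
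\enddemo

We call these identifications {\it standard}. They form the finite group
$$
\Cal Z=(P^\vee\cap\frak t_H)/(Q^\vee_{\frak h}\oplus L),
$$
where $Q^\vee_{\frak h}$ is the coroot lattice of $\frak h$. The coset is {\it Maverick} if it has any other identification. By Prop. 2.2(3), $\Lambda(M)$ determines $M$. So a coset is Maverick if and only if some identification has a first entry which is not a $J_\xi$ with $\xi\in P^\vee\cap\frak t_H$. These $J_\xi$ correspond to the central elements of $G$ which lie in $H$.

\heading \S3. The double commutant \endheading

\proclaim{Theorem 3.1}
Suppose that each $\frak h_i$ satisfies one of the following conditions:
\roster
\item"(i)" it is not contained in a single simple factor of $\frak g$ of level one;
\item"(ii)" it is contained in a factor of level one which is classical or $G_2$, and $\frak h$ is saturated.
\endroster
Then $A$ is the sum of the distinct simple currents $J_\xi$ with $\xi\in Q^\vee\cap\frak t_H$. In other words, the double commutant is the net generated by $LH$.
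\endproclaim

The proof rests on two lemmas.

\proclaim{Lemma 3.2}
Suppose that $\mu$ occurs in some $\Cal H^\Lambda$, and that $\mu\otimes\mu^*$ and $A$ have only the vacuum in common. Then $\mu$ centralizes $A$.
\endproclaim
\demo{Proof}
We have $\text{End}_A(A\otimes\mu)=\text{Hom}(\mu\otimes\mu^*,A)=\Bbb C$, so $A\otimes\mu$ is simple. Since $\mu$ is contained in a local $A$-module $M$, there is a nonzero module map $A\otimes\mu\to M$. Hence $A\otimes\mu$ is local.
\enddemo

\proclaim{Lemma 3.3}
If $0\neq\nu\subset\mu\otimes\mu^*$, then $\nu_z=0$ and
$$
0<\Delta_\nu\leq\sum_i\frac{(\mu_i,\mu_i+2\rho_i)+(\mu_i,\mu_i)}{\ell_i+h_i^\vee}<4\Delta_\mu .
$$
\endproclaim
\demo{Proof}
In the dominance order $\nu_i\leq\mu_i+\mu_i^*$, and the Casimir eigenvalue increases in this order. Its value at $\mu_i+\mu_i^*$ is $2(\mu_i,\mu_i+2\rho_i)+2(\mu_i,\mu_i^*)$, and $(\mu_i,\mu_i^*)\leq(\mu_i,\mu_i)$. The last inequality of the lemma holds because $(\mu_i,\rho_i)>0$ when $\mu_i\neq0$.
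\enddemo

\demo{Proof of Th. 3.1}
Let $\lambda\subset A$. We show that each $\lambda_i$ centralizes the subcategory $\Cal R$ of $\Cal C(\frak h_i,\ell_i)$. Then $\lambda$ is a simple current by Lemma 2.3(3), and Lemma 2.4 with $\Lambda=0$ gives the theorem. The currents $J_\xi$ with $\xi\in Q^\vee\cap\frak t_H$ are exactly those created by the loops in $H$. Recall that all constituents of $A$ have integer conformal weight.

{\it Case (i).} Here $\ell_i\geq2$, and $\ell_i>j_{ia}$ for every $a$. The weight $\theta_i$ occurs in some $\Cal H^\Lambda$. Indeed, if $\frak h_i$ projects nontrivially to two factors of $\frak g$, then $\frak g$ contains a copy of $\theta_i$ orthogonal to $\frak h$. Otherwise $\frak h_i\subset\frak g_a$ with $k_a\geq2$. Then the adjoint weight of $\frak g_a$ is integrable, and its lowest energy space $\frak g_a$ contains $\frak h_i$.

Suppose that $0\neq\nu\subset\theta_i\otimes\theta_i$ occurs in $A$. By Lemma 3.3,
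$$
0<\Delta_\nu\leq\frac{2h_i^\vee+2}{\ell_i+h_i^\vee}<2 .
$$
So $\Delta_\nu=1$, and $\nu\neq\theta_i$ because $\Delta_{\theta_i}<1$. Thus $\nu$ is a constituent of $\frak g$, hence of some $\frak g_a$, and there it is orthogonal to the image of $\frak h_i$.

Now consider the vacuum representation of $\frak g_a$ {\it at level one}. In it $\nu$ consists of vectors of energy one which are primary for $\frak h_i$ at level $j_{ia}$. Since $j_{ia}<\ell_i$, their conformal weight for $\frak h_i$ is greater than $\Delta_\nu=1$. This contradicts the positivity of the coset energy.

By Lemma 3.2, $\theta_i$ centralizes $A$. By Lemma 2.3(2), $\lambda_i$ centralizes $\Cal R$.

{\it Case (ii).} Let $\frak h_i\subset\frak g_a$, and let $\Lambda$ be the defining representation of $\frak g_a$. Its conformal weight at level one is $\frac{n-1}{2n}$, $\frac12$, $\frac{2n+1}{4n+8}$, $\frac25$ for $su(n)$, $so(n)$, $C_n$, $G_2$ respectively. Choose a constituent $\mu$ of its lowest energy space with $\mu_i\neq0$. Then $\Delta_\mu\leq\frac12$.

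By Lemma 3.3, a nonzero common constituent of $\mu\otimes\mu^*$ and $A$ would have conformal weight one. This is impossible because $\frak h$ is saturated. So $\mu$ centralizes $A$, and therefore $\lambda_i$ centralizes $\mu_i\otimes\mu_i^*$. If $(\mu_i,\theta_i)<\ell_i$, we conclude by Lemma 2.3(4) and (2).

Otherwise $(\mu_i,\mu_i)\geq\ell_i^2/2$, and Lemma 2.3(1) gives $\frac12\geq\Delta_\mu\geq\ell_i/4$. If $\ell_i=2$, then equality holds throughout, so $\mu=\theta_i$, and we conclude as in case (i). If $\ell_i=1$, then $\Cal R$ is trivial in the simply laced types. In the other types the fusion rules are those of the Ising model ($B_n$), of $SU(2)_n$ ($C_n$), or Fibonacci ($G_2$, $F_4$). In each of these, $\mu_i\otimes\mu_i^*$ generates $\Cal R$ unless $\mu_i$ is invertible. The nontrivial invertible object has conformal weight $\frac12$ for $B_n$ and $\frac n4$ for $C_n$. So the only case left is the vector representation of $B_n$, including $C_2=B_2$. Its weight $\frac12$ forces the other components of $\mu$ to vanish. Hence $\lambda_i$ centralizes $\mu_i$ itself, which generates $\Cal R$.
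\enddemo

Under the assumptions of Th. 3.1, the category $\Cal D$ is an explicit simple current extension. Prop. 2.2 then expresses all identifications through the finite dimensional $\frak h$-module $\frak g$. In the next section we work this out.

\heading \S4. Field identifications \endheading

A simple factor of $\frak g$ contained in $\frak h$ contributes a trivial factor to the coset and can be discarded. In this section we assume:
\roster
\item"($*$)" no $\frak h_i$ is an ideal of $\frak g$, and no $\frak h_i$ is contained in a single simple factor of $\frak g$ of level one.
\endroster

\subheading{4.1 Reduction to level two}
Let $\frak s$ be simple, and let $\frak m\subset\frak s$ be a proper semisimple subalgebra. We call this inclusion {\it binary} if the vacuum representation of $\frak s$ at level one is a finite direct sum of simple currents of $\frak m$ of order at most two. In particular it is a conformal inclusion at level one.

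\proclaim{Theorem 4.1}
Assume ($*$). Then $\frak h\subset\frak g$ is a direct product of binary inclusions taken at level two and of an inclusion all of whose identifications are standard. In particular the coset is not Maverick if no $\frak h_i$ is contained in a single simple factor of level at most two.
\endproclaim
\demo{Proof}
By Th. 3.1, $A$ is a sum of simple currents. The module $A\otimes\theta_i$ is simple and local, by case (i) of its proof.

Suppose first that $A\otimes\theta_i\in\Cal F$ for every $i$. Let $M\in\Cal F'$ and $\lambda\subset M$. Then $M$ centralizes $A\otimes\theta_i$ in $\Cal D$, which means that $\lambda$ centralizes $\theta_i$ in $\Cal C_{\frak h}$. By Lemma 2.3, $\lambda$ is a simple current. By Prop. 2.2(3) and Lemma 2.4, all identifications are standard.

Now suppose that $A\otimes\theta_i\notin\Cal F$ for some $i$. We show that a binary inclusion at level two splits off. The theorem then follows by induction on the number of factors of $\frak g$.

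The weight $\theta_i$ does not occur in $\Cal H^0$, so $\frak h_i$ projects nontrivially to just one factor $\frak g_a$, and $k_a\geq2$ by ($*$). Let $\mu$ be the highest weight of any irreducible $\frak h$-submodule of $\frak g_a$ which is orthogonal to $\frak h_i$ and has $\mu_i\neq0$. Such submodules exist because $\frak h_i$ is not an ideal. They are orthogonal to the projection of $\frak h$ to $\frak g_a$. So they consist of primary vectors, both in $\Cal H^0$ and in the level one vacuum representation of $\frak g_a$.

Integrability in the latter gives $(\mu_i,\theta_i)\leq j_{ia}<\ell_i$. Hence $\theta_i\subset\mu\otimes\mu^*$ by Lemma 2.3(4). If $A\otimes\mu$ were simple, it would belong to $\Cal F$, and so would $A\otimes\theta_i$. Thus $A\otimes\mu$ is not simple, and $\mu$ is fixed by a nontrivial $J_\xi\subset A$.

We may take $\xi_z=0$ and each component of $\xi$ zero or dominant minuscule. Then
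$$
0\neq\xi=\mu-w_\xi\mu\in Q^\vee .
$$
Every simple factor of $\frak h$ in which $\xi$ has a nonzero component acts nontrivially on $\frak g_a$. So the sum of these factors projects injectively to $\frak g_a$, and the component of $\xi$ in the coroot lattice of $\frak g_a$ is nonzero. On the other hand $\mu$ is the orthogonal projection of a root of $\frak g_a$. Therefore
$$
2k_a\leq\|\xi\|^2\leq4\|\mu\|^2\leq\frac8{k_a}. \tag 4.1
$$

It follows that $k_a=2$ and that equality holds throughout (4.1). Thus $w_\xi\mu=-\mu$, so $\mu$ is self-dual and $\xi=2\mu$. Moreover $\xi$ lies in $\frak g_a$, with $(\xi,\xi)=2$. Consequently $\mu_z=0$, and every simple factor of $\frak h$ on which $\mu$ is nontrivial lies inside $\frak g_a$. Let $\frak m\subset\frak g_a$ be the sum of all such factors, for all the weights $\mu$ above.

Passing to level one halves the form $\langle\,,\rangle$ on $\frak g_a$, so that $\mu$ is now identified with $\xi$. Hence, at level one, $\mu$ generates the simple current $J_\xi$ of $\frak m$. This current is self-dual, and has conformal weight $\frac12(\xi,\xi)=1$ and zero coset energy.

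The subspace $\frak h_i+[\frak h_i,\frak g_a]$ is spanned by $\frak h_i$ and these submodules $\mu$. The Lie algebra which it generates is also normalized by the centralizer of $\frak h_i$. So it is an ideal, and equals $\frak g_a$. Therefore the level one vacuum representation of $\frak g_a$ is generated over $\frak m$ by these simple currents, and $\frak m\subset\frak g_a$ is binary. The other factors of $\frak h$, and $\frak z$, act trivially on the generators of $\frak g_a$ just found. Hence they project to zero in $\frak g_a$, and $\frak m\subset\frak g_a$ is a direct factor of $\frak h\subset\frak g$.
\enddemo

\subheading{4.2 Sectors and fusion rules}
The group $\Cal Z$ acts on pairs by $\xi(\Lambda,\lambda)=(J_\xi\otimes\Lambda,J_\xi\otimes\lambda)$. We write $N$ for the fusion coefficients of $\Cal C_G$ and $\Cal C_{\frak h}$, and $d$ for statistical dimensions.

\proclaim{Theorem 4.2}
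Assume ($*$), and that no direct factor of $\frak h\subset\frak g$ is one of the level two inclusions (a)--(e) of \S1. Then: \par
(1) $\Cal H_{\Lambda,\lambda}\neq0$ if and only if $\lambda$ is the restriction to $\frak t_H$ of an element of $\Lambda+Q$. \par
(2) For such pairs, $d_{(\Lambda,\lambda)}=d_\Lambda d_\lambda$, and
$$
\dim\text{\rm Hom}\bigl((\Lambda,\lambda),(\Lambda',\lambda')\bigr)=\#\{\xi\in\Cal Z:\ \xi(\Lambda,\lambda)=(\Lambda',\lambda')\}.
$$
(3) Their products are given by
$$
(\Lambda,\lambda)(\Lambda',\lambda')=\bigoplus_{\Lambda'',\lambda''}N_{\Lambda\Lambda'}^{\Lambda''}N_{\lambda\lambda'}^{\lambda''}(\Lambda'',\lambda'').
$$
(4) Every irreducible sector of the coset is contained in some $(\Lambda,\lambda)$, and $\dim\Cal C_{G/H}=\dim\Cal C_G\dim\Cal C_{\frak h}/|\Cal Z|^2$.
\endproclaim
\demo{Proof}
By Th. 4.1 and Th. 4.3 below, $B=\bigoplus_{\xi\in\Cal Z}J_\xi\boxtimes\bar J_\xi$. The monodromy of the summand $\xi$ with $\Lambda\boxtimes\bar\lambda$ is $e^{2\pi i(\Lambda-\lambda)(\xi)}$. So $B\otimes(\Lambda\boxtimes\bar\lambda)$ is local if $\Lambda-\lambda$ is integral on $P^\vee\cap\frak t_H$, and has no local submodule otherwise. The lattice dual to $P^\vee\cap\frak t_H$ is the restriction of $Q$. Hence Prop. 2.2(1) gives (1), and identifies the nonzero $(\Lambda,\lambda)$ with free $B$-modules. Now (2), (3) and (4) are the usual properties of the free module functor.
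\enddemo

In particular $(\Lambda,\lambda)$ is irreducible exactly when its stabilizer in $\Cal Z$ is trivial.

\subheading{4.3 The Maverick cosets}

\proclaim{Theorem 4.3}
A binary inclusion taken at level two is Maverick if and only if it is, up to automorphism, one of (a)--(e) of \S1.
\endproclaim

We first list the binary inclusions.

\proclaim{Lemma 4.4}
Up to automorphism, the binary inclusions are (a), (c), (d), (e), the inclusions $\bigoplus_rso(n_r)\subset so(\sum_rn_r)$ with all $n_r\geq3$, and
$$
A_1A_1\subset G_2,\qquad C_3A_1\subset F_4,\qquad A_5A_1\subset E_6. \tag 4.2
$$
\endproclaim
\demo{Proof}
Let $\frak h\subset\frak g$ be binary, and work at level one. The simple currents in the vacuum representation form an elementary abelian $2$-group. A nontrivial character of this group defines an involution of $\frak g$. Its fixed subalgebra $\frak m$ contains $\frak h$, so it is semisimple and conformal in $\frak g$. By Cartan's classification and a comparison of central charges, $\frak m\subset\frak g$ is one of
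$$
\gather
so(n)\subset su(n),\qquad so(p)\oplus so(q)\subset so(p+q)\quad(p,q\geq3),\\
C_4\subset E_6,\qquad A_7,\ D_6A_1\subset E_7,\qquad D_8,\ E_7A_1\subset E_8,
\endgather
$$
or one of (4.2). All of these are binary.

Since $\frak h\subset\frak m$ is conformal, $\frak h$ is the sum of its intersections with the simple factors of $\frak m$. Each intersection is the whole factor, or is a binary subalgebra of a factor of level one. In addition, the $\frak h$-constituents of $\frak g/\frak m$ must be self-dual simple currents. These conditions are also sufficient, and we argue by induction on $\dim\frak g$.

The algebras $su(2)$ and $C_n$ ($n\geq2$) have no binary subalgebra. In $su(n)$ the subalgebra $so(n)$ has level greater than one. So there is nothing further for $su(n)$, $G_2$, $F_4$, or below $C_4\subset E_6$.

For $so(p)\oplus so(q)$, the two vector representations must restrict to sums of simple currents. This excludes the triality images of $so(5)\oplus so(3)$ in a factor $so(8)$, and leaves $\bigoplus so(n_r)$.

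For $A_5A_1\subset E_6$, the only candidate is $so(6)\subset A_5$. It fails because $\wedge^3\Bbb C^6$ splits into two modules which are not self-dual.

For $A_7\subset E_7$, the candidate $so(8)\subset A_7$ is binary, since $\wedge^4\Bbb C^8$ splits into two self-dual simple currents.

For $D_6A_1\subset E_7$ and $D_8\subset E_8$, a half-spin representation restricts to self-dual simple currents of $\bigoplus so(n_r)$ exactly when all $n_r$ are divisible by $4$. This gives the remaining entries of (d) and (e).

For $E_7A_1\subset E_8$, the $56$-dimensional module excludes $A_7$ and $so(8)$, because its constituents of dimension $28$ are not self-dual simple currents. The other binary subalgebras of $E_7$ give entries of (e).
\enddemo

\demo{Proof of Th. 4.3}
Let $\Cal E\subset\Cal C_G$ be the image of the functor in Prop. 2.2(3). It consists of the $\Lambda$ which contain a vector of zero coset energy. It is a fusion subcategory, and it can only grow when $\frak h$ is enlarged.

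{\it The inclusions (4.2).} These have maximal rank, so $H$ contains the center of $G$. If the coset were Maverick, then $\Cal E$ would contain the adjoint weight, by Lemma 2.3(2). Its conformal weight at level two is $\frac23$, $\frac9{11}$, $\frac67$ respectively, and it would be congruent modulo $\Bbb Z$ to some $\Delta_\lambda$. But the denominators of the $\Delta_\lambda$ are powers of $2$ in the first case, and involve only the primes $2$ and $3$ in the other two. So these cosets are not Maverick.

{\it The orthogonal series.} Put $n=\sum_{r=1}^sn_r$ and $g=\gcd(n_r)$. The theory $so(n)_2$ is the orbifold of the lattice theory $su(n)_1$ by the involution $-1$. The inclusion $\bigoplus so(n_r)_2\subset\bigoplus su(n_r)_1$ is conformal. So the coset energy is that of the $s-1$ free bosons orthogonal to $\bigoplus A_{n_r-1}$ in $A_{n-1}$.

On the twisted modules this energy is at least $(s-1)/16>0$. On the module of the lattice coset $A_{n-1}+\omega_j$, $0\leq j\leq n/2$, it has a kernel if and only if that coset meets the span of $\bigoplus A_{n_r-1}$. This happens if and only if $n$ divides every $jn_r$, that is, $n$ divides $jg$.

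If $g\geq3$, take $j=n/g$. Then $0<j<n/2$, and this module is the irreducible module $\wedge^j\Bbb C^n$ of $so(n)_2$. It is not a simple current, so the coset is Maverick. If $g=2$, only $j=0$ and $j=n/2$ occur. These modules are sums of simple currents, and $H$ has maximal rank. If $g=1$, only $j=0$ occurs. Its nontrivial summand corresponds to the kernel of $Spin(n)\to SO(n)$, which lies in $H$. So for $g\leq2$ the coset is not Maverick.

{\it The inclusions (a) and (c), $A_7\subset E_7$ and $D_8\subset E_8$.} All simple factors of $\frak h$ have the same index $j$ and the same dual Coxeter number $h'$. If $h^\vee$ is the dual Coxeter number of $\frak g$, one checks in each case that $h'/j=h^\vee/2-1$. The module $\frak g/\frak h$ has conformal weight $1$ at level one. So at level two its conformal weight is
$$
\frac{j+h'}{2j+h'}=\frac{h^\vee}{h^\vee+2}.
$$
This is the conformal weight of the adjoint weight $\theta$ of $\frak g$. Hence $\theta\in\Cal E$, and the coset is Maverick.

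{\it The inclusion $so(8)\subset A_7\subset E_7$.} By the previous case, $\theta$ of $E_7$ is identified with $\wedge^4\Bbb C^8$ of $A_7$. The square $\theta\otimes\theta$ has a summand $\Lambda$ which is not invertible. As the functor of Prop. 2.2(3) is a tensor functor, $\Lambda$ is identified with a weight $\lambda$ in the root lattice of $A_7$. By (a) and Lemma 2.3(2), $\lambda$ contains a vector of zero energy for the coset $so(8)\subset A_7$. So $\Lambda\in\Cal E$.

{\it The remaining entries of (d) and (e).} They contain $A_1^n\subset E_n$, $n=7,8$, so it is enough to treat these two. Let $\beta$ be half the sum of the $n$ positive roots of $A_1^n$. It lies in the weight lattice of $E_n$, and $(\beta,\beta)=n/2$. It is an extremal weight of the module $\Lambda$ of dimension $912$ for $E_7$, and of dimension $3875$ for $E_8$. At level two these have conformal weights $\frac{21}{16}$ and $\frac32$. The vector of weight $\beta$ is a highest weight vector of spin $\frac12$ for each $A_1$. So its conformal weight for $\frak h$ is $\frac{3n}{16}$, and its coset energy is zero. Neither $\Lambda$ is of the form $J_\xi$, so both cosets are Maverick.
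\enddemo

\heading \S5. A rational theory which is not a coset \endheading

In this section $G$, $H$ and the levels are arbitrary.

\subheading{5.1 Quadratic dimensions}
Let $\Bbb K$ be a real quadratic field. All dimensions below are Frobenius-Perron dimensions. We say that a braided fusion category {\it involves} $\Bbb K$ if the dimension of some fusion subcategory generates $\Bbb K$.

The dimension of an object is totally real and is maximal in absolute value among its Galois conjugates. Hence a Galois automorphism which fixes a sum or a product of such dimensions fixes the absolute value of each term (cf. \S2 of [GS]). It follows that a category involves $\Bbb K$ if and only if it has a simple object $X$ with $\Bbb Q(d_X^2)=\Bbb K$. It also follows that subcategories of a category of integer dimension have integer dimension.

\proclaim{Lemma 5.1}
(1) $\Cal D_1\boxtimes\Cal D_2$ involves $\Bbb K$ if and only if one of the factors does. \par
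(2) If there is a dominant braided tensor functor $\Cal D_1\to\Cal D_2$, then $\Cal D_1$ involves $\Bbb K$ if and only if $\Cal D_2$ does. \par
(3) Let $\Cal L$ be a fusion subcategory of a modular category $\Cal M$, with $\dim\Cal M/\dim\Cal L\in\Bbb Z$. Then $\Cal M$ involves $\Bbb K$ if and only if $\Cal L$ does. \par
(4) Let $X$ be a connected \'etale algebra in a product $\Cal D_1\boxtimes\dots\boxtimes\Cal D_n$ of modular categories, and let $X_j=X\cap\Cal D_j$. If the category of local $X$-modules involves $\Bbb K$, then so does some $(\Cal D_j)^0_{X_j}$.
\endproclaim
\demo{Proof}
(1) follows from the preceding remarks.

Ad (2): By [DMNO], $\Cal D_2$ is the category of modules over an \'etale algebra in the M\"uger center of $\Cal D_1$. This algebra is $\text{Fun}(\Gamma/\Gamma_0)$ in a Tannakian subcategory $\text{Rep}\,\Gamma$. So $\Cal D_1$ and $\Cal D_2$ are equivariantizations of one category, by $\Gamma$ and $\Gamma_0$. The dimension of a simple equivariant object is an integer multiple of the dimension of each of its constituents.

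Ad (3): The centralizer $\Cal S=\Cal L'$ has integer dimension. For a fusion subcategory $\Cal K\subset\Cal M$, Th. 3.10 of [DGNO] gives
$$
\dim(\Cal K\cap\Cal L)\,\dim\Cal S=\dim\Cal K\,\dim(\Cal S\cap\Cal K').
$$
So $\dim(\Cal K\cap\Cal L)$ is a rational multiple of $\dim\Cal K$.

Ad (4): By induction we may assume that $n=2$, and then that $X_1=X_2=1$. Let $\Cal M$ be the category of local $X$-modules. With $\Cal K_j$ as in (2.1), put $\Cal L_j=\Cal K_j'$. The free module functor embeds $\Cal L_1$ and $\Cal L_2$ in $\Cal M$, and the images centralize each other. Since $\dim X=\dim\Cal K_j$, we have $\dim\Cal M=\dim\Cal L_1\dim\Cal L_2$. So the subcategory $\Cal L$ generated by the two images satisfies
$$
\dim\Cal M/\dim\Cal L=\dim(\Cal L_1\cap\Cal L_2).
$$
This is an integer, because $\Cal L_1\cap\Cal L_2$ is symmetric. Now apply (3), then (2) to $\Cal L_1\boxtimes\Cal L_2\to\Cal L$, and then (1).
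\enddemo

Let $\Cal N$ be a completely rational net and $\Gamma$ a finite group of automorphisms. The centralizer of $\text{Rep}\,\Gamma$ in $\text{Rep}\,\Cal N^\Gamma$ has index $|\Gamma|$, and maps dominantly to $\text{Rep}\,\Cal N$ ([M]). By (2) and (3), $\text{Rep}\,\Cal N$ involves $\Bbb K$ if and only if $\text{Rep}\,\Cal N^\Gamma$ does. In particular this property is unchanged by simple current extensions.

\subheading{5.2 The Haagerup net}

\proclaim{Theorem 5.2}
Suppose that $\Bbb K$ is ramified at a prime $p\geq13$. Then no $\Cal C_{G/H}$ involves $\Bbb K$.
\endproclaim
\demo{Proof}
Gannon and Schopieray computed the field generated by $\dim\Cal C(\frak s,\ell)$ for all $\frak s$ and $\ell$ (Figures 1 and 2 of [GS]). The only quadratic fields which occur are generated by $\sqrt2$, $\sqrt3$, $\sqrt5$, $\sqrt6$ and $\sqrt{21}$. By Lemma 2.3(2), the dimension of a fusion subcategory of $\Cal C(\frak s,\ell)$ is a rational multiple of $\dim\Cal C(\frak s,\ell)$, or lies in $\Bbb Q(\sqrt5)$. So the category of a WZW net does not involve $\Bbb K$, and neither does that of a simple current extension of one.

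Apply Lemma 5.1(4) to the algebra $B$ of Prop. 2.2. The factors are the $\Cal C(\frak g_a,k_a)$, a pointed category, and the reverses of the $\Cal C(\frak h_i,\ell_i)$. By Lemma 2.4, $B$ meets each $\Cal C(\frak g_a,k_a)$ trivially. It meets the factor of $\frak h_i$ in the double commutant of $\frak h_i$ alone. It is therefore enough to prove that $\Cal D=(\Cal C_{\frak h})^0_A$ does not involve $\Bbb K$ when $\frak h$ is simple, say of level $\ell$.

Suppose that $\frak h$ is not contained in a factor of level one of type $E$ or $F$. Then Th. 3.1 applies to $\frak h$ in case (i), and to its saturation in case (ii). So the double commutant is a simple current extension of a WZW net, and we are done.

Now let $\frak h\subset\frak g_a$, with $\frak g_a$ of level one and of type $E$ or $F$. The central charge of $\frak g_a$ is at most $8$. If the inclusion is conformal, then the double commutant is the WZW net of $\frak g_a$. Otherwise the coset $\frak h\subset\frak g_a$ has central charge at least $\frac12$ by [FQS], so
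$$
\frac{\ell\dim\frak h}{\ell+h^\vee}\leq\frac{15}2 . \tag 5.1
$$

If $\frak h$ is $A_1$ or $A_2$, then $A$ consists of simple currents unless $\ell+h^\vee\in\{8,12,24,30\}$, by the classification of modular invariants ([CIZ], [Ga1]). For other $\frak h$ with $\ell\geq2$, (5.1) leaves $B_2$ with $\ell\leq9$, $G_2$ and $A_3$ with $\ell\leq4$, and $B_3$, $C_3$, $A_4$, $D_4$ with $\ell=2$. In all of these $\ell+h^\vee\leq12$. For $\ell=1$, either $\frak h=C_n$ with $n\leq4$, or all dimensions lie in $\Bbb Q(\sqrt2)$ or $\Bbb Q(\sqrt5)$.

By the quantum Weyl formula, the dimensions in $\Cal C(\frak h,\ell)$ lie in the field of roots of unity of order $12(\ell+h^\vee)$. So in every remaining case they lie in a field unramified at $p$. The dimensions in $\Cal D$ are ratios of dimensions in $\Cal C(\frak h,\ell)$, so $\Cal D$ does not involve $\Bbb K$.
\enddemo

By [Hu] and [DJX] there is a completely rational conformal net $\Cal N_{Hg}$ whose category of representations is the Drinfeld center of the even part of the Haagerup subfactor. This category has dimension $\bigl(\frac12(39+9\sqrt{13})\bigr)^2$, so it involves $\Bbb Q(\sqrt{13})$.

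\proclaim{Corollary 5.3}
Consider the smallest class of nets which contains all coset nets, all lattice nets and all holomorphic nets, and which is closed under tensor products and under passing in either direction between a net and its orbifold by a finite group. This class does not contain $\Cal N_{Hg}$. It does not contain $\Cal N_{Hg}\otimes\Cal N$ either, for any completely rational net $\Cal N$.
\endproclaim
\demo{Proof}
By Th. 5.2, Lemma 5.1(1) and the remark after that lemma, no net in the class involves $\Bbb Q(\sqrt{13})$. Every $\Cal N_{Hg}\otimes\Cal N$ does.
\enddemo

\heading References \endheading
\roster
\item"{[Be]}" A. Beauville, {\it Conformal blocks, fusion rules and the Verlinde formula}, Israel Math. Conf. Proc. 9 (1996), 75-96.
\item"{[BKL]}" M. Bischoff, Y. Kawahigashi and R. Longo, {\it Characterization of 2D rational local conformal nets and its boundary conditions: the maximal case}, Doc. Math. 20 (2015), 1137-1184.
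\item"{[CIZ]}" A. Cappelli, C. Itzykson and J.-B. Zuber, {\it The A-D-E classification of minimal and $A_1^{(1)}$ conformal invariant theories}, Comm. Math. Phys. 113 (1987), 1-26.
\item"{[CKLW]}" S. Carpi, Y. Kawahigashi, R. Longo and M. Weiner, {\it From vertex operator algebras to conformal nets and back}, Mem. Amer. Math. Soc. 254 (2018).
\item"{[DGNO]}" V. Drinfeld, S. Gelaki, D. Nikshych and V. Ostrik, {\it On braided fusion categories I}, Selecta Math. 16 (2010), 1-119.
\item"{[DJ1]}" D. Dunbar and K. Joshi, {\it Characters for coset conformal field theories and Maverick examples}, Int. J. Mod. Phys. A 8 (1993), 4103-4121.
\item"{[DJ2]}" D. Dunbar and K. Joshi, {\it Maverick examples of coset conformal field theories}, Mod. Phys. Lett. A 8 (1993), 2803-2814.
\item"{[DJX]}" C. Dong, X. Jiao and F. Xu, {\it On the Haagerup vertex operator algebras}, arXiv:2611.04778.
\item"{[DMNO]}" A. Davydov, M. M\"uger, D. Nikshych and V. Ostrik, {\it The Witt group of non-degenerate braided fusion categories}, J. Reine Angew. Math. 677 (2013), 135-177.
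\item"{[DNO]}" A. Davydov, D. Nikshych and V. Ostrik, {\it On the structure of the Witt group of braided fusion categories}, Selecta Math. 19 (2013), 237-269.
\item"{[EG]}" D. Evans and T. Gannon, {\it The exoticness and realisability of twisted Haagerup-Izumi modular data}, Comm. Math. Phys. 307 (2011), 463-512.
\item"{[FFRS]}" J. Fr\"ohlich, J. Fuchs, I. Runkel and C. Schweigert, {\it Correspondences of ribbon categories}, Adv. Math. 199 (2006), 192-329.
\item"{[FQS]}" D. Friedan, Z. Qiu and S. Shenker, {\it Details of the non-unitarity proof for highest weight representations of the Virasoro algebra}, Comm. Math. Phys. 107 (1986), 535-542.
\item"{[FSS]}" J. Fuchs, A. N. Schellekens and C. Schweigert, {\it The resolution of field identification fixed points in diagonal coset theories}, Nucl. Phys. B 461 (1996), 371-404.
\item"{[Ga1]}" T. Gannon, {\it The classification of affine $SU(3)$ modular invariant partition functions}, Comm. Math. Phys. 161 (1994), 233-263.
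\item"{[Ga2]}" T. Gannon, {\it Exotic quantum subgroups and extensions of affine Lie algebra VOAs, part I}, arXiv:2301.07287.
\item"{[Ge]}" D. Gepner, {\it Field identification in coset conformal field theories}, Phys. Lett. B 222 (1989), 207-212.
\item"{[GS]}" T. Gannon and A. Schopieray, {\it Algebraic number fields generated by Frobenius-Perron dimensions in fusion rings}, arXiv:1912.12260.
\item"{[Gui]}" B. Gui, {\it Unbounded field operators in categorical extensions of conformal nets}, arXiv:2010.03095.
\item"{[HRW]}" S.-M. Hong, E. Rowell and Z. Wang, {\it On exotic modular tensor categories}, Commun. Contemp. Math. 10 (2008), 1049-1074.
\item"{[Hu]}" T.-C. Huang, {\it Haagerup conformal field theory at central charge eight}, arXiv:2610.14441.
\item"{[Kac]}" V. G. Kac, {\it Infinite dimensional Lie algebras}, 3rd edition, Cambridge University Press, 1990.
\item"{[KW]}" V. G. Kac and M. Wakimoto, {\it Modular and conformal invariance constraints in representation theory of affine algebras}, Adv. Math. 70 (1988), 156-236.
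\item"{[L]}" R. Longo, {\it Conformal subnets and intermediate subfactors}, Comm. Math. Phys. 237 (2003), 7-30.
\item"{[M]}" M. M\"uger, {\it Conformal orbifold theories and braided crossed $G$-categories}, Comm. Math. Phys. 260 (2005), 727-762.
\item"{[MS]}" G. Moore and N. Seiberg, {\it Taming the conformal zoo}, Phys. Lett. B 220 (1989), 422-430.
\item"{[PSW]}" B. Pedrini, C. Schweigert and J. Walcher, {\it New maverick coset theories}, Phys. Lett. B 466 (1999), 206-210.
\item"{[Sa]}" S. Sawin, {\it Closed subsets of the Weyl alcove and TQFTs}, Pacific J. Math. 228 (2006), 305-324.
\item"{[Sch]}" A. Schopieray, {\it Level bounds for exceptional quantum subgroups in rank two}, Internat. J. Math. 29 (2018), 1850034.
\item"{[SY]}" A. N. Schellekens and S. Yankielowicz, {\it Field identification fixed points in the coset construction}, Nucl. Phys. B 334 (1990), 67-102.
\item"{[X1]}" F. Xu, {\it Algebraic coset conformal field theories}, Comm. Math. Phys. 211 (2000), 1-43.
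\item"{[X3]}" F. Xu, {\it Mirror extensions of local nets}, Comm. Math. Phys. 270 (2007), 835-847.
\endroster
\enddocument
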